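\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\rk}{\operatorname{rank}}

\title[Level-set entropy and complex partitioning]{Level-set entropy and
polynomial partitioning over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a set of $n$ points in $\CC^d$. The polynomial partitioning
theorem of Guth and Katz relies on the fact that a real hypersurface
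disconnects space, which a complex hypersurface never does. We prove that its
combinatorial conclusion holds over $\CC$ nevertheless. For every $D\ge1$
there is a nonzero complex polynomial $f$ of degree at most $D$ such that
$P\setminus Z(f)$ splits into $O(D^d)$ cells of size $O(n/D^d)$, and every
complex variety of dimension $k$ and degree $\delta$ meets
\[
    O(\delta D^k)
\]
cells. We also prove a partition theorem with no exceptional hypersurface.
The cells are cut out of level sets of normalized polynomials, and are counted
by an entropy estimate modeled on one of Tikhomirov. As consequences, the
incidence bounds of Pach--Sharir, Fox--Pach--Sheffer--Suk--Zahl and
Guth--Katz hold over $\CC$ with the real exponents and no $\varepsilon$-loss,
and $n$ points of $\CC^2$, not all on an isotropic line, determine
$\Omega(n/\log n)$ distances.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
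\tableofcontents

\section{Introduction}

\subsection{Literature Overview}

For a finite point set $P$ and a finite family $\mathcal V$ of sets, let
$I(P,\mathcal V)$ be the number of pairs $(x,V)\in P\times\mathcal V$ with
$x\in V$. The Szemer\'edi--Trotter theorem \cite{ST} says that $n$ points and
$L$ lines in $\R^2$ satisfy
\begin{equation}\label{eq:ST}
    I(P,\cL)\le C\bigl(n^{2/3}L^{2/3}+n+L\bigr).
\end{equation}
Most modern extensions of \eqref{eq:ST} rest on the {\it polynomial
partitioning theorem} of Guth and Katz \cite{GK}. Given $n$ points in $\R^d$
and $D\ge1$, it supplies a nonzero polynomial $f$ of degree at most $D$ such
that each of the $O(D^d)$ connected components of $\R^d\setminus Z(f)$
contains $O(n/D^d)$ of the points. A $k$-dimensional variety of bounded degree
enters only $O(D^k)$ components \cite{BB,SoT}. Guth and Katz used this to
bound incidences with lines in $\R^3$, and deduced that $n$ points of $\R^2$
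determine $\Omega(n/\log n)$ distances. The method also gives the
Pach--Sharir bound for algebraic curves \cite{PS} and the Zarankiewicz-type
theorem of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}. The
$\varepsilon$-losses in \cite{FPSSZ} were later removed by Walsh \cite{Walsh}
and by Tidor and Yu \cite{TY}.

Much less is known over $\CC$. The bound \eqref{eq:ST} was proved in $\CC^2$
by T\'oth \cite{Toth} and, by a different method, by Zahl \cite{Zahl}.
Solymosi and Tao \cite{SoT} treated varieties that meet transversally, with an
additional factor $n^\varepsilon$. Sheffer, Szab\'o and Zahl \cite{SSZ}
obtained the Pach--Sharir bound for complex curves, again up to
$n^\varepsilon$; for Cartesian products the loss can be avoided \cite{SdZ}.
For lines in $\CC^3$, Koll\'ar \cite{Kollar} gave bounds which match those of
\cite{GK} for points of bounded multiplicity and are weaker for rich points.
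Sheffer and Zahl \cite{SZ} recovered the real exponents for rich points up to
$\varepsilon$, and obtained $\Omega(n^{1-\varepsilon})$ distinct distances in
$\CC^2$. Bounds valid over every field appear in \cite{MST}. We also
understand that M.~Lewko has recently announced a planar point--line bound
over arbitrary fields. We do not use it, and we claim no novelty for
\eqref{eq:ST} itself.

The common obstacle is that the complement of a complex hypersurface is
connected. The usual response is to partition $\R^{2d}$ by a real polynomial.
The points may then fall on a real hypersurface, which is not a complex
variety and requires a separate analysis. In \cite{SoT,SSZ,SZ} this analysis
is done for polynomials of bounded degree, and iterating it produces the
factor $n^\varepsilon$. The question behind these works can be put as follows.

\begin{problem}[Partitioning in complex space]\label{prob}
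Does the polynomial partitioning theorem hold in $\CC^d$, with a complex
hypersurface and with all dimensions measured over $\CC$? In particular, do
the bounds of \cite{PS,FPSSZ,GK} hold over $\CC$ with no loss in the
exponents?
\end{problem}

There is a second approach to complex incidence geometry, which uses Hermitian
positivity in place of topology. Matrix scaling and a trace--rank inequality
yield Sylvester--Gallai theorems over $\CC$ \cite{BDWY}, and Dvir and Gopi
\cite{DG} combined such rank bounds with the Veronese map to study rich lines.
These arguments do not produce partitions, but they are the closest
precedents for ours within incidence geometry.

\subsection{Main Results}

We answer both questions of Problem~\ref{prob} affirmatively. The main tool is
a version of the level-set entropy estimate which Tikhomirov \cite{Tikh}
introduced to study sparse random embeddings.

Varieties may be reducible. The {\it degree} of a variety is the sum of the
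degrees of its irreducible components, and $Z(f)$ is the zero set of $f$.

\begin{theorem}[Main result]\label{thm:main}
For every $d\ge1$ there is $C=C(d)$ with the following property. Let
$P\subset\CC^d$ be a set of $n$ points and let $D\ge1$. Then there are a
nonzero polynomial $f\in\CC[z_1,\dots,z_d]$ of degree at most $D$ and a
partition of $P\setminus Z(f)$ into at most $CD^d$ cells such that
\begin{itemize}
\item every cell has at most $Cn/D^d$ points;
\item every variety $V\subset\CC^d$ of dimension $k$ and degree $\delta$ meets
at most $C\delta D^k$ cells.
\end{itemize}
\end{theorem}

As in the real case, all of $P$ may lie on $Z(f)$. Our second theorem has no
exceptional set. It is a complex counterpart of Matou\v sek's partition
theorem \cite{Mat} and of the multilevel partitions of \cite{TY}.

\begin{definition}[Crossing and complexity]
A set $V$ \emph{crosses} a set $Q$ if $Q\cap V$ and $Q\setminus V$ are both
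nonempty. A subset of $\CC^d$ is \emph{constructible of complexity $\kappa$}
if it is a Boolean combination of at most $\kappa$ zero sets of polynomials of
degree at most $\kappa$.
\end{definition}

\begin{theorem}[Partition without an exceptional set]\label{thm:cross}
For every $d\ge2$ there is $C=C(d)$ with the following property. Let
$P\subset\CC^d$ be a set of $n$ points and let $1\le r\le n$. Then $P$ can be
partitioned into cells of sizes between $n/(Cr)$ and $Cn/r$ so that, for every
polynomial $g$ of degree $\delta\ge1$, the set $Z(g)$ crosses at most
\[
    C\,\delta\log(2\delta)\;r^{1-1/d}
\]
cells.
\end{theorem}

\begin{remark}[Optimality]
The order $r^{1-1/d}$ cannot be improved. Let $P=\{1,\dots,M\}^d$ and
$r\le n/(2C)$. Each cell $Q$ has at least two points, so it is crossed by at
least $|Q|^{1/d}$ of the $dM$ axis-parallel hyperplanes that meet $P$. By
averaging, one of these hyperplanes crosses $\Omega(r^{1-1/d})$ cells.
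\end{remark}

We give three applications.

\begin{corollary}[Zarankiewicz bounds over $\CC$]\label{cor:zar}
Let $d,q\ge2$ and $s,\kappa\ge1$ be integers. Let $P\subset\CC^d$ be a set of
$n$ points, and let $\mathcal V$ be a family of $L$ constructible sets of
complexity $\kappa$. Assume one of the following.
\begin{enumerate}
\item[(a)] Any $q$ points of $P$ lie together in at most $s$ members of
$\mathcal V$.
\item[(b)] Any $s$ points of $P$ lie together in at most $s$ members of
$\mathcal V$, and the members of $\mathcal V$ are fibers $\{x:(x,y)\in E\}$ of
one constructible set $E\subset\CC^d\times\CC^q$ of complexity $\kappa$.
\end{enumerate}
Then
\[
    I(P,\mathcal V)\le C(d,q,s,\kappa)
    \Bigl(n^{\frac{q(d-1)}{qd-1}}L^{\frac{d(q-1)}{qd-1}}+n+L\Bigr).
\]
\end{corollary}

\begin{corollary}[The Guth--Katz bound in $\CC^3$]\label{cor:lines}
Let $P$ be a set of $n$ points and $\cL$ a set of $L$ lines in $\CC^3$, with at
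most $s$ of the lines in any plane. Then, for an absolute constant $C$,
\[
    I(P,\cL)\le C\bigl(n^{1/2}L^{3/4}+n^{2/3}L^{1/3}s^{1/3}+n+L\bigr).
\]
\end{corollary}

\begin{corollary}[Distinct distances in $\CC^2$]\label{cor:dist}
Let $P\subset\CC^2$ be a set of $n\ge2$ points which is not contained in a
line of slope $\pm i$. Then $(x-x')^2+(y-y')^2$ takes at least $cn/\log n$
values as $(x,y)$ and $(x',y')$ range over $P$. Here $c>0$ is an absolute
constant.
\end{corollary}

\begin{remark}[Comparison with earlier bounds]
For $d=2$, Corollary~\ref{cor:zar}(a) removes the factor $n^\varepsilon$ from
\cite{SSZ}, and the case $d=q=2$ gives a short proof of \eqref{eq:ST} over
$\CC$. In higher dimensions the gain over the general bounds known to us is
polynomial. For instance, if $d=q=3$ and $L=n$, then part (b) gives
$O(n^{3/2})$. Applying the real theorem in $\R^6\times\R^6$ gives
$O(n^{12/7})$, and the field-independent bound \eqref{eq:weak} below gives
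$O(n^{5/3})$. Corollary~\ref{cor:dist} replaces $n^{1-\varepsilon}$ in
\cite{SZ} by the bound that Guth and Katz proved over $\R$.
\end{remark}

\begin{remark}[Scope]
Both theorems hold over every algebraically closed field of characteristic
zero. Indeed, the coordinates of $P$ generate a subfield which embeds in
$\CC$, the embedding preserves the Hilbert functions of all subsets of $P$, and
varieties enter the proofs only through Lemma~\ref{lem:hilbert}, which does
not depend on the field. Theorem~\ref{thm:cross} fails in positive
characteristic, because finite planes violate \eqref{eq:ST}. Our cells are
subsets of $P$, and we assert nothing about sets defined by real inequalities.
\end{remark}

\subsection{Technical Overview}

\subsubsection{Level sets in place of connected components}
Let $h_m(A)$ be the dimension of the space of functions on $A\subset\CC^d$
given by polynomials of degree at most $m$, and put $h=h_m(P)$. Suppose first
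that no subset of $P$ has a larger ratio $|A|/h_m(A)$ than $P$ itself. There is
then a polynomial map $\psi:\CC^d\to\CC^h$ of degree at most $m$ such that the
unit vectors $u_x=\psi(x)/\norm{\psi(x)}$ satisfy a Parseval identity
\[
    \sum_{x\in P}\tau_x\,u_xu_x^*=\mathrm{Id},\qquad \tau_x\ge \frac h{2n}.
\]
For every unit vector $v$, the level set
\begin{equation}\label{eq:level}
    \{x\in P:\ |\langle u_x,v\rangle|\ge\beta\}
\end{equation}
therefore has at most $2\beta^{-2}n/h$ points. When $h$ is of order $m^d$, this
is the size that a cell should have. Our cells are well separated pieces of
such level sets.

\subsubsection{Entropy of level sets}
It remains to bound the number of separated level sets that a variety can
meet. The volumetric bound in $\CC^h$ is exponential in $h$, and is of no use.
Tikhomirov \cite[Lemma~3.1]{Tikh} faced a similar difficulty when counting the
$s$-element subsets of level sets of a Parseval frame. He passed to $s$-fold
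products of the linear forms, and used the Parseval identity to bound the
count in terms of the dimension of the space of products.

We use the same mechanism. In our setting the space of products is small: a
product of $s$ coordinates of $\psi$ has degree at most $sm$, so on a set $V$
such products span at most $h_{sm}(V)\le s^dh_m(V)$ dimensions. Among $N$
separated unit vectors, the $s$th tensor powers become linearly independent
when $s$ is of order $\log N$. This bounds $N$ by $h_m(V)$ up to a power of a
logarithm. To remove the logarithm, we put the whole space of polynomials of
degree at most $sm$ in Parseval position and multiply by just one more factor.
If there are many separated points, this factor must enlarge the span by a
fixed proportion. But the span grows by at most $(1+1/s)^d$, so a constant $s$
suffices.

\subsubsection{Dense subsets}
A subset with a large ratio $|A|/h_m(A)$ obstructs the Parseval identity. For
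Theorem~\ref{thm:main} we place such a subset on the hypersurface, and build
$\psi$ from the polynomials that vanish on it. For Theorem~\ref{thm:cross} we
instead raise $m$ until the largest ratio drops to the desired cell size, and
then work inside a subset that maximizes $|A|/h_m(A)^{1+1/\log m}$. The
slightly superlinear exponent forces every hypersurface of low degree to split
this subset very unevenly. A crossed cell must meet the smaller side, to which
the entropy bound applies.

\section{Notation and Preliminaries}

\subsection{Global notation}
We write $\norm\cdot$ and $\langle\cdot,\cdot\rangle$ for the standard
Hermitian norm and inner product, and $\norm\cdot_{\rm HS}$ for the
Hilbert--Schmidt norm. Logarithms are natural. Through
Section~\ref{sec:partitions}, the constants $c,C>0$ depend only on $d$. The
notation $a\lesssim b$ means $a\le Cb$.

\begin{definition}[Hilbert function]
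Let $\mathcal P_m$ be the space of complex polynomials of degree at most $m$
on $\CC^d$. For $A\subset\CC^d$, let $h_m(A)$ be the dimension of the space of
restrictions of these polynomials to $A$. In particular
$h_m(\varnothing)=0$.
\end{definition}

The {\it rank} of a set of vectors is the dimension of its span. The Veronese
map $\nu_m$, whose coordinates are the monomials of degree at most $m$,
satisfies $\rk\nu_m(A)=h_m(A)$. Every polynomial map $\phi$ of degree at most
$m$ is a linear image of $\nu_m$, so
\begin{equation}\label{eq:rank}
    \rk\phi(A)\le h_m(A)\le\binom{m+d}d\le(m+1)^d.
\end{equation}

\subsection{Hilbert functions}
The following facts are classical.

\begin{lemma}[Growth and splitting]\label{lem:hilbert}
Let $A\subset\CC^d$ and $m\ge1$.
\begin{enumerate}
\item[(i)] For $0\le m'\le m$ we have $h_{m'}(A)\ge(m'/m)^d\,h_m(A)$.
\item[(ii)] If $g$ is a polynomial of degree $\delta\ge1$, then
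\[
    h_m(A\cap Z(g))+h_m(A\setminus Z(g))
    \le\Bigl(1+\frac{d\delta}m\Bigr)h_m(A).
\]
\item[(iii)] A variety $V$ of dimension $k$ and degree $\delta$ satisfies
$h_m(V)\le\delta\binom{m+k}k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a monomial order that refines the order by degree. Call a monomial
standard if it is not the leading monomial of a polynomial vanishing on $A$.
Divisors of standard monomials are standard, and exactly $h_j(A)$ standard
monomials have degree at most $j$. Let $S_j$ be the set of
$(\alpha_0,\dots,\alpha_d)\in\mathbb Z_{\ge0}^{d+1}$ with sum $j$ for which
$z_1^{\alpha_1}\cdots z_d^{\alpha_d}$ is standard. Then $|S_j|=h_j(A)$, and
lowering a positive coordinate of an element of $S_j$ by one gives an element
of $S_{j-1}$. Hence
\[
    j|S_j|=\sum_{\alpha\in S_j}\sum_{i=0}^d\alpha_i
    \le\sum_{\alpha\in S_{j-1}}\sum_{i=0}^d(\alpha_i+1)=(j+d)|S_{j-1}|.
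\]
Multiplying these inequalities gives
$h_{m'}(A)\ge h_m(A)\prod_{i=1}^d\frac{m'+i}{m+i}$, which implies (i).

(ii) The claim is trivial if $\delta>m$. Otherwise, consider restriction from
$A$ to $A\cap Z(g)$. Its kernel contains the restriction of
$g\,\mathcal P_{m-\delta}$ to $A$, which has dimension
$h_{m-\delta}(A\setminus Z(g))$. By (i),
\[
    h_m(A)-h_m(A\cap Z(g))\ge h_{m-\delta}(A\setminus Z(g))
    \ge\Bigl(1-\frac{d\delta}m\Bigr)h_m(A\setminus Z(g)).
\]
Since $h_m(A\setminus Z(g))\le h_m(A)$, this proves (ii).

(iii) For irreducible $V$ this is Chardin's inequality \cite{Chardin}. The
general case follows by summing over the components.
\end{proof}

\subsection{Parseval position}
The next lemma is a one-sided form of the radial isotropic position of Barthe
\cite{Barthe} and Forster \cite{Forster}. We include the usual variational
proof.

\begin{definition}[Spread maps]
Let $A\subset\CC^d$ be finite and nonempty, and let $t>0$. A polynomial map
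$\phi$ is \emph{$t$-spread on $A$} if $|B|\le t\,\rk\phi(B)$ for every
$B\subset A$.
\end{definition}

\begin{lemma}[Parseval position]\label{lem:parseval}
Let $\phi$ be a polynomial map of degree at most $m$ which is $t$-spread on
$A$, and put $h=\rk\phi(A)$. Then there are a polynomial map
$\psi:\CC^d\to\CC^h$ of degree at most $m$, with no zeros on $A$, and numbers
$\tau_x\in[1/(2t),1]$ such that the vectors $u_x=\psi(x)/\norm{\psi(x)}$
satisfy
\begin{equation}\label{eq:parseval}
    \sum_{x\in A}\tau_x\,u_xu_x^*=\mathrm{Id}_h.
\end{equation}
\end{lemma}

\begin{proof}
After composing $\phi$ with a linear map, we may assume that the vectors
$v_x=\phi(x)$, $x\in A$, span $\CC^h$. They are nonzero, since $\phi$ is
$t$-spread. For $w\in[0,\infty)^A$ put
\[
    M(w):=\sum_{x\in A}e^{w_x}v_xv_x^*,\qquad
    \Phi(w):=\log\det M(w)-\frac1{2t}\sum_{x\in A}w_x.
\]
Scan $A$ in order of decreasing $w_x$, and keep a point whenever its vector is
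not in the span of the earlier ones. The kept points form a set $B_w$ that
indexes a basis, and
\[
    \sum_{x\in B_w}w_x=\int_0^\infty\rk\{v_x:w_x>y\}\,dy
    \ge\frac1t\int_0^\infty|\{x:w_x>y\}|\,dy=\frac1t\sum_{x\in A}w_x.
\]
Let $\gamma>0$ be the least squared modulus of the determinant of a basis
chosen from the $v_x$. The Cauchy--Binet formula gives
$\det M(w)\ge\gamma\exp(\sum_{x\in B_w}w_x)$. Thus
$\Phi(w)\ge\log\gamma+\frac1{2t}\sum_xw_x$, and $\Phi$ attains its minimum on
$[0,\infty)^A$. At a minimizer $w$ all partial derivatives are nonnegative,
that is,
\[
    \tau_x:=e^{w_x}v_x^*M(w)^{-1}v_x\ge\frac1{2t}.
\]
The map $\psi:=M(w)^{-1/2}\phi$ satisfies \eqref{eq:parseval}, and
\eqref{eq:parseval} implies $\tau_x\le1$.
\end{proof}

\section{Entropy of Level Sets}

\subsection{An entropy bound in terms of the Hilbert function}

Let $\psi$ be a polynomial map from $\CC^d$ to some $\CC^N$. Outside its zero
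set, define
\[
    u_x:=\frac{\psi(x)}{\norm{\psi(x)}},\qquad
    \varrho_\psi(x,y):=\sqrt{1-|\langle u_x,u_y\rangle|^2}
    =\frac1{\sqrt2}\norm{u_xu_x^*-u_yu_y^*}_{\rm HS}.
\]
This is a pseudometric, and its balls are level sets of the form
\eqref{eq:level}. A set is {\it $\sigma$-separated} if any two of its points
are at distance at least $\sigma$. Note that the next estimate depends neither
on $N$ nor on the coefficients of $\psi$.

\begin{lemma}[Entropy bound]\label{lem:entropy}
Let $\psi$ be a polynomial map of degree at most $m$, where $m\ge1$, and let
$0<\sigma\le1$. Let $Y\subset\CC^d$ be a finite set on which $\psi$ has no
zeros and which is $\sigma$-separated for $\varrho_\psi$. Then, with
$s:=\lceil8d/\sigma^2\rceil$,
\[
    |Y|\le2h_{sm}(Y)\le2s^d\,h_m(Y).
\]
\end{lemma}

\begin{proof}
The second inequality is Lemma~\ref{lem:hilbert}(i). Suppose that the first
one fails. Choose a nonempty $A\subset Y$ maximizing $|A|/h_{sm}(A)$, and put
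\[
    h:=h_{sm}(A),\qquad t:=|A|/h>2.
\]
By maximality, $\nu_{sm}$ is $t$-spread on $A$. Lemma~\ref{lem:parseval} gives
a polynomial map $\chi$ of degree at most $sm$ and scalar multiples
$a_x\in\CC^h$ of the vectors $\chi(x)$ such that
\[
    \sum_{x\in A}a_xa_x^*=\mathrm{Id}_h,\qquad
    \tau_x:=\norm{a_x}^2\in[1/(2t),1].
\]
Taking the trace of this identity and of its square, we get
\[
    \sum_{x\in A}\tau_x=h,\qquad
    \sum_{x,y\in A}|\langle a_x,a_y\rangle|^2=h.
\]
A fixed proportion of the last sum lies off the diagonal:
\begin{equation}\label{eq:offdiag}
    \sum_{x\ne y}|\langle a_x,a_y\rangle|^2
    =\sum_{x\in A}\tau_x(1-\tau_x)
    \ge\frac{|A|-h}{2t}=\frac{t-1}{2t}\,h\ge\frac h4.
\end{equation}

Let $G$ be the Gram matrix of the tensors $a_x\otimes u_x$, $x\in A$. Its
entries are $\langle a_x,a_y\rangle\langle u_x,u_y\rangle$, and its trace is
$h$. For $x\ne y$ we have $|\langle u_x,u_y\rangle|^2\le1-\sigma^2$. Hence
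\eqref{eq:offdiag} gives
\begin{equation}\label{eq:HS-upper}
    \norm G_{\rm HS}^2\le\Bigl(1-\frac{\sigma^2}4\Bigr)h.
\end{equation}
On the other hand, $a_x\otimes u_x$ is a scalar multiple of
$\chi(x)\otimes\psi(x)$, and $\chi\otimes\psi$ is a polynomial map of degree at
most $(s+1)m$. By \eqref{eq:rank} and Lemma~\ref{lem:hilbert}(i),
\[
    \rk G\le h_{(s+1)m}(A)\le(1+1/s)^d\,h.
\]
The Cauchy--Schwarz inequality for the nonzero eigenvalues of $G$ yields
\[
    \norm G_{\rm HS}^2\ge\frac{(\operatorname{tr}G)^2}{\rk G}
    \ge\Bigl(1-\frac ds\Bigr)h\ge\Bigl(1-\frac{\sigma^2}8\Bigr)h.
\]
This contradicts \eqref{eq:HS-upper}.
\end{proof}

\begin{remark}
Applying the trace--rank inequality to entrywise products of Gram matrices is
an idea of Welch \cite{Welch}; see also Alon \cite{Alon}.
\end{remark}

\subsection{Application: Separated cells}

The Parseval identity shows that level sets are small, and the entropy bound
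shows that few of them cover the set. Together they produce cells. Clustering
in radial isotropic position was used, for a different purpose, in \cite{DSW}.
From now on put
\[
    \sigma:=1/8,\qquad C_0:=2(512d)^d.
\]

\begin{lemma}[Separated cells]\label{lem:cells}
Let $m\ge1$ and $K\ge1$. Suppose that some polynomial map of degree at most $m$
is $t$-spread on $A$, and that $h_m(A)\le K|A|/t$. Then there are disjoint sets
$Q_1,\dots,Q_J\subset A$ such that
\begin{enumerate}
\item[(i)] $t/(2C_0K)\le|Q_j|\le3t$ for every $j$;
\item[(ii)] $|Q_1|+\dots+|Q_J|\ge|A|/(12C_0K)$;
\item[(iii)] every $B\subset A$ meets at most $C_0h_m(B)$ of the sets $Q_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma~\ref{lem:parseval} and write $\varrho=\varrho_\psi$. For
$y\in A$, the identity \eqref{eq:parseval} gives
$\sum_x\tau_x|\langle u_x,u_y\rangle|^2=1$. Every $x$ with
$\varrho(x,y)\le1/2$ contributes at least $3/(8t)$ to this sum. Therefore
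\begin{equation}\label{eq:ball}
    |\{x\in A:\varrho(x,y)\le4\sigma\}|\le3t.
\end{equation}

Let $Y$ be a maximal $\sigma$-separated subset of $A$. By
Lemma~\ref{lem:entropy}, $|Y|\le C_0K|A|/t$. Assign each point of $A$ to a
center in $Y$ at distance less than $\sigma$. This divides $A$ into at most
$|Y|$ classes, each of size at most $3t$. Discard the classes with fewer than
$t/(2C_0K)$ points. At least half of $A$ remains.

Call two remaining classes adjacent if their centers are at distance at most
$3\sigma$. A class and all its neighbors lie within distance $4\sigma$ of its
center, so by \eqref{eq:ball} they number at most $6C_0K$ in total. The
adjacency graph therefore has a proper coloring with at most $6C_0K$ colors.
Let $Q_1,\dots,Q_J$ be the classes of the color that covers the most points.
Then (i) and (ii) hold.

Points in different sets $Q_j$ are at distance greater than $\sigma$. Given
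$B\subset A$, choose one point from each nonempty intersection $B\cap Q_j$.
These points form a $\sigma$-separated subset of $B$, and
Lemma~\ref{lem:entropy} gives (iii).
\end{proof}

\section{Construction of the partitions}\label{sec:partitions}

\subsection{Partitioning outside a hypersurface}

\begin{lemma}[One round]\label{lem:round}
There is $c_1=c_1(d)\in(0,1/2)$ with the following property. Let $t>0$, and
let $S\subset\CC^d$ be a finite set with $|S|\ge t$. Then there are an integer
$m$ with $1\le m\le(d!\,|S|/t)^{1/d}$, a nonzero $g\in\mathcal P_m$, and
disjoint sets $Q_1,\dots,Q_J\subset S$, where $J\ge0$, such that
\begin{enumerate}
\item[(i)] $c_1t\le|Q_j|\le3t$ for every $j$;
\item[(ii)] $Z(g)\cup Q_1\cup\dots\cup Q_J$ contains at least $c_1|S|$ points
of $S$;
\item[(iii)] every set $V\subset\CC^d$ meets at most $C_0h_m(V)$ of the sets
$Q_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
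Let $m$ be the least nonnegative integer with $\binom{m+d}d>|S|/t$. Then
$m\ge1$ and $\binom{m-1+d}d\le|S|/t$. This gives the stated bound on $m$, and
also
\begin{equation}\label{eq:dim-round}
    \binom{m+d}d\le(d+1)\frac{|S|}t.
\end{equation}
Choose $B\subset S$ maximizing $|B|-t\,h_m(B)$. Comparison with the empty set
shows that $h_m(B)\le|S|/t<\dim\mathcal P_m$. Hence the space $W$ of
polynomials in $\mathcal P_m$ that vanish on $B$ is nonzero. Let $g$ be any
nonzero element of $W$. If $|B|\ge|S|/2$, we take $J=0$.

Otherwise put $A:=S\setminus B$, and let $\phi$ be a polynomial map whose
coordinates form a basis of $W$. For every $A'\subset A$, the maximality of $B$
gives
\[
    \rk\phi(A')=h_m(A'\cup B)-h_m(B)\ge|A'|/t.
\]
Thus $\phi$ is $t$-spread on $A$. By \eqref{eq:dim-round},
$h_m(A)\le2(d+1)|A|/t$. Lemma~\ref{lem:cells} with $K=2(d+1)$ now supplies the
sets $Q_j$, and we may take $c_1=1/(48(d+1)C_0)$.
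\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $n\ge1$. Put
\[
    C_1:=\frac{(d!)^{1/d}}{1-(1-c_1)^{1/d}},\qquad
    t:=\Bigl(\frac{C_1}D\Bigr)^dn,\qquad S_0:=P.
\]
As long as $|S_i|\ge t$, apply Lemma~\ref{lem:round} to $S_i$. It gives a
degree $m_i$, a polynomial $g_i$ and a family of cells. Obtain $S_{i+1}$ from
$S_i$ by removing these cells and the zeros of $g_i$. When fewer than $t$
points remain, let them form one last cell.

Since $|S_i|\le(1-c_1)^in$, we have
\[
    \sum_im_i\le C_1(n/t)^{1/d}=D.
\]
So $f:=\prod_ig_i$ is nonzero and has degree at most $D$; the empty product is
$1$. The cells are disjoint and cover $P\setminus Z(f)$. Each has at most $3t$
points, and their number is at most $1+n/(c_1t)\lesssim D^d$. Delete the
points of $Z(f)$ from the cells.

Let $V$ have dimension $k\ge1$ and degree $\delta$. By
Lemma~\ref{lem:hilbert}(iii), the number of cells it meets is at most
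\[
    1+C_0\delta\sum_i(2m_i)^k\le1+2^dC_0\,\delta D^k.
\]
If $k=0$, then $V$ consists of $\delta$ points and the bound is trivial.
\end{proof}

\subsection{Subsets that hypersurfaces split unevenly}

The following lemma takes the place of a decomposition into irreducible
varieties. Its proof is similar in spirit to the extraction of sublinear
expanders from graphs \cite{KS}.

\begin{lemma}[Uneven splitting]\label{lem:uneven}
Let $T\ge1$, and let $S\subset\CC^d$ be a finite set with $|S|>3^dT$. Then
there are an integer $m\ge\frac12(|S|/T)^{1/d}$ and a nonempty $A\subset S$
such that, with $t:=|A|/h_m(A)$,
\begin{enumerate}
\item[(i)] $cT\le t\le T$, and $\nu_m$ is $t$-spread on $A$;
\item[(ii)] for every polynomial $g$ of degree $\delta\ge1$,
\[
    \min\bigl\{h_m(A\cap Z(g)),\,h_m(A\setminus Z(g))\bigr\}
    \le C\,\frac{\delta\log(2\delta)}m\,h_m(A).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
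For $j\ge1$, let $F(j)$ be the maximum of $|B|/h_j(B)$ over nonempty
$B\subset S$. By interpolation, $F(j)=1$ for $j\ge|S|$. Let $m\ge1$ be least
with $F(m)\le T$. Then
\[
    (m+1)^d\ge h_m(S)\ge|S|/T>3^d.
\]
Hence $m\ge3$ and $m\ge\frac12(|S|/T)^{1/d}$. By Lemma~\ref{lem:hilbert}(i),
$F(m)\ge2^{-d}F(m-1)>2^{-d}T$.

Put $\theta:=1/\log m$, and choose a nonempty $A\subset S$ maximizing
$|A|/h_m(A)^{1+\theta}$. Every nonempty $B$ has $1\le h_m(B)\le m^{2d}$, and so
$1\le h_m(B)^\theta\le e^{2d}$. It follows that $e^{-2d}F(m)\le t\le F(m)$.
Moreover, by maximality,
\begin{equation}\label{eq:superlinear}
    \frac{|B|}{|A|}\le\Bigl(\frac{h_m(B)}{h_m(A)}\Bigr)^{1+\theta}
    \le\frac{h_m(B)}{h_m(A)}\qquad(B\subset A).
\end{equation}
This proves (i).

For (ii), let $a\le b\le1$ be the two numbers $h_m(A\cap Z(g))/h_m(A)$ and
$h_m(A\setminus Z(g))/h_m(A)$, and put $\eta:=d\delta/m$. By
\eqref{eq:superlinear} and Lemma~\ref{lem:hilbert}(ii),
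\[
    a^{1+\theta}+b^{1+\theta}\ge1,\qquad a+b\le1+\eta.
\]
Since $b^{1+\theta}\le b$, these inequalities give
\begin{equation}\label{eq:a}
    a(1-a^\theta)\le\eta.
\end{equation}
We must show that $z:=am$ is at most $C\delta\log(2\delta)$. This is clear if
$\eta>1/2$ or $z\le1$. In the remaining case, $1/m<a\le3/4$. Then
$\theta\log(1/a)\in(0,1)$, so $1-a^\theta\ge\frac12\theta\log(1/a)$. Also
$\log(1/a)>1/4$. Hence \eqref{eq:a} gives
\[
    z\le2d\delta\,\frac{\log m}{\log(1/a)}
    =2d\delta\Bigl(1+\frac{\log z}{\log(1/a)}\Bigr)
    \le2d\delta(1+4\log z).
\]
As $1+4\log z\le8\sqrt z$, we first get $z\le(16d\delta)^2$. Substituting this
into the logarithm proves (ii).
\end{proof}

\subsection{Partitioning the whole set}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Put $T:=n/r\ge1$, and start with $S=P$. As long as $|S|>3^dT$, take $m,A,t$
from Lemma~\ref{lem:uneven}, apply Lemma~\ref{lem:cells} to $A$ with $K=1$,
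and remove the resulting cells $Q_1,\dots,Q_J$ from $S$. Their sizes lie
between $cT$ and $3T$, and
\[
    J\ge\frac{|A|}{36C_0t}=\frac{h_m(A)}{36C_0}.
\]

Let $g$ have degree $\delta\ge1$. A cell of this round which is crossed by
$Z(g)$ meets both $A\cap Z(g)$ and $A\setminus Z(g)$. By
Lemmas~\ref{lem:cells}(iii) and \ref{lem:uneven}(ii), the number of such cells
is at most
\begin{equation}\label{eq:round-cross}
    C\,\frac{\delta\log(2\delta)}m\,h_m(A)
    \lesssim\delta\log(2\delta)\Bigl(\frac T{|S|}\Bigr)^{1/d}J.
\end{equation}
Number all the cells in reverse order of construction. There are at most $Cr$
of them, and the round that produced the $i$th cell started with $|S|\ge ciT$.
Summing \eqref{eq:round-cross} over the rounds, we see that $Z(g)$ crosses at
most
\[
    C\delta\log(2\delta)\sum_{i\le Cr}i^{-1/d}
    \lesssim\delta\log(2\delta)\,r^{1-1/d}
\]
cells. Here we used $d\ge2$.

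At most $3^dT$ points are left over. Add them to one of the cells, which raises
the number of crossed cells by at most one. If no cell was constructed, then
$T\le n\le3^dT$, and we let $P$ be the only cell.
\end{proof}

\section{Completion of the main results}

With the partitions in hand, the corollaries follow the pattern of the real
proofs in \cite{FPSSZ,GK}. We give the details in order to confirm that no
other step depends on the real field.

\subsection{Zarankiewicz bounds}

\begin{proof}[Proof of Corollary~\ref{cor:zar}]
Constants in this proof depend on $d,q,s,\kappa$. We first note that
\begin{equation}\label{eq:weak}
    I(P',\mathcal V')\lesssim|P'|\,|\mathcal V'|^{1-1/q}+|\mathcal V'|
    \qquad(P'\subset P,\ \mathcal V'\subset\mathcal V).
\end{equation}
In case (a) this is the K\H ov\'ari--S\'os--Tur\'an theorem. In case (b) we use
\cite[Theorem~2.1]{FPSSZ}. That theorem gives \eqref{eq:weak} for any set
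system which has $O(z^q)$ traces on every set of $z$ points and whose incidence
graph omits a fixed complete bipartite graph. The trace of a fiber of $E$ on
$z$ given points is determined by the zero pattern, at the parameter
$y\in\CC^q$, of at most $\kappa z$ polynomials of degree at most $\kappa$. Over
any field there are $O(z^q)$ such patterns \cite{RBG}. Hence \eqref{eq:weak}
holds in both cases.

We may assume $L\ge1$. Let $C_2$ be the constant of Theorem~\ref{thm:cross},
and put
\[
    r_0:=(n^q/L)^{\frac d{qd-1}},\qquad r_1:=\frac n{C_2\max\{s,q\}},\qquad
    r:=\min\{r_0,r_1\}.
\]
The first term of the asserted bound equals $Lr_0^{1-1/d}$. If $r_0<1$, then
\eqref{eq:weak} gives $I(P,\mathcal V)\lesssim L$. If $r_1<1$, then $n$ is
bounded and the same conclusion holds. So assume $r\ge1$, and apply
Theorem~\ref{thm:cross}.

Each cell has at least $\max\{s,q\}$ points, and is therefore contained in at
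most $s$ members of $\mathcal V$. Containments thus account for at most $sn$
incidences. Let $L_j$ be the number of members of $\mathcal V$ that cross the
$j$th cell. A constructible set crosses a cell only if one of its defining
hypersurfaces does, so $\sum_jL_j\lesssim Lr^{1-1/d}$.

If $r=r_1$, the cells have bounded size, and the remaining incidences number
$O(Lr^{1-1/d})=O(Lr_0^{1-1/d})$. If $r=r_0$, then \eqref{eq:weak} and
H\"older's inequality bound them by a constant multiple of
\[
    \frac nr\sum_jL_j^{1-1/q}+\sum_jL_j
    \lesssim nL^{1-1/q}r^{-\frac{q-1}{qd}}+Lr^{1-1/d}
    =2Lr_0^{1-1/d}.\qedhere
\]
\end{proof}

Taking $d=q=2$ and $s=1$ in (a) gives \eqref{eq:ST} in $\CC^2$. By a generic
projection, \eqref{eq:ST} also holds for points and lines in $\CC^3$.

\subsection{Lines in three dimensions}

We need the standard description of flat points from \cite{EKS,GK}. Recall
also that, by B\'ezout's theorem, two coprime polynomials of degrees $\delta$
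and $\delta'$ on $\CC^3$ vanish together on at most $\delta\delta'$ lines.

\begin{lemma}[Flat points]\label{lem:flat}
Let $g$ be an irreducible polynomial on $\CC^3$ of degree $\delta\ge2$. There
is a polynomial $g^*$ of degree at most $3\delta$, not divisible by $g$, which
vanishes at every smooth point of $Z(g)$ that lies on three lines contained in
$Z(g)$.
\end{lemma}

\begin{proof}
Let $H$ be the Hessian of $g$, viewed as a symmetric bilinear form, and let
$e_1,e_2,e_3$ be the standard basis. At a smooth point, the vectors
$\nabla g\times e_i$ span the tangent plane. Put
$g_{ij}:=H(\nabla g\times e_i,\nabla g\times e_j)$. These polynomials have
degree at most $3\delta$.

The direction $v$ of a line in $Z(g)$ is tangent and satisfies $H(v,v)=0$. A
binary quadratic form that vanishes in three distinct directions is zero. So
all the $g_{ij}$ vanish at the points in question. If $g$ divided every
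$g_{ij}$, then near a smooth point $Z(g)$ would be the graph of a holomorphic
function with vanishing second derivatives, and hence a plane. As $\delta\ge2$,
one of the $g_{ij}$ can serve as $g^*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lines}]
We describe a step that halves the number of lines. Throughout, $n\ge1$ is the
original number of points. Let $P$ and $\cL$ be the current sets, with
$l:=|\cL|\ge8$. Apply Theorem~\ref{thm:main} with
\[
    D:=\min\bigl\{\lceil n^{1/2}l^{-1/4}\rceil,\
    \lfloor\sqrt{l/8}\rfloor\bigr\}.
\]
We may assume that $f$ is square-free. Write $Z=Z(f)$.

\smallskip
\noindent\emph{Points or lines outside $Z$.}
Let $l_j$ be the number of lines that meet the cell $Q_j$. Then
$\sum_jl_j\lesssim Dl$ and $\sum_j|Q_j|^2\lesssim n^2/D^3$. By \eqref{eq:ST} in
each cell and H\"older's inequality,
\[
    I(P\setminus Z,\cL)\lesssim n^{2/3}l^{2/3}D^{-1/3}+Dl+|P\setminus Z|.
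\]
The lines not contained in $Z$ have at most $Dl$ incidences with $P\cap Z$.

\smallskip
\noindent\emph{Special points.}
Let $P'$ consist of the points of $P$ which are singular on $Z$, together with
the smooth points that lie on a nonplanar component and on three lines
contained in $Z$. Let $\cL'$ consist of the lines of $\cL$ which lie in the
singular locus of $Z$, or in $Z(g)\cap Z(g^*)$ for a nonlinear irreducible
factor $g$ of $f$. A generic directional derivative of $f$ is coprime to $f$,
so
\[
    |\cL'|\le D^2+3D^2\le l/2.
\]
A line of $\cL\setminus\cL'$ contained in $Z$ lies in exactly one component. It
contains at most $D$ singular points and, by Lemma~\ref{lem:flat}, at most $3D$
other points of $P'$. Such lines have at most $4Dl$ incidences with $P'$.

\smallskip
\noindent\emph{The other points of $Z$.}
A point of $(P\cap Z)\setminus P'$ is smooth. If its component is not a plane,
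the point lies on at most two lines contained in $Z$. For a planar component
$\pi$, let $n_\pi$ count the smooth points of $Z$ in $P\cap\pi$, and let
$l_\pi\le s$ count the lines of $\cL$ in $\pi$ which are not in the singular
locus. No point or line is counted for two planes, and so
\[
    \sum_\pi(n_\pi l_\pi)^{2/3}\le s^{1/3}\sum_\pi n_\pi^{2/3}l_\pi^{1/3}
    \le n^{2/3}l^{1/3}s^{1/3}.
\]
Applying \eqref{eq:ST} in each plane and collecting all terms, we obtain
\begin{equation}\label{eq:step}
    I(P,\cL)\le I(P',\cL')+C\bigl(n^{2/3}l^{2/3}D^{-1/3}+Dl
    +n^{2/3}l^{1/3}s^{1/3}+|P\setminus P'|\bigr).
\end{equation}

\smallskip
\noindent\emph{Summation.}
Repeat the step with $(P',\cL')$ until fewer than $8$ lines remain. Those lines
have at most $8n$ incidences, and the terms $|P\setminus P'|$ add up to at most
$n$. In every step, $Dl\le n^{1/2}l^{3/4}+l$. If $D\ge n^{1/2}l^{-1/4}$, the
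first term in the parentheses of \eqref{eq:step} is at most $n^{1/2}l^{3/4}$.
Otherwise $D=\lfloor\sqrt{l/8}\rfloor$ and $l\lesssim n^{2/3}$, and that term is
$O(n^{2/3}l^{1/2})$. Since $l$ decreases geometrically, the terms of this last
kind add up to $O(n)$. Each remaining term sums to a constant multiple of its
value at $l=L$.
\end{proof}

\subsection{Distinct distances}

We use the Elekes--Sharir reduction \cite{ES,GK}. Isotropic lines in $\CC^2$
give rise to planes that contain many lines, a complication also met in
\cite{RNR,SZ}. For points of bounded multiplicity we need the following result,
due to Guth and Katz \cite{GK} over $\R$ and proved over $\CC$ in
\cite{Kollar}.

\begin{theorem}[Guth--Katz, Koll\'ar]\label{thm:two-rich}
Suppose that a set of at most $n^2$ lines in $\CC^3$ has at most $Kn$ lines in
any plane or irreducible quadric. Then at most $C(K)n^3$ points lie on two or
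more of the lines.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
In the coordinates $p_1=x+iy$ and $p_2=x-iy$, the quantity to be studied is
\[
    \Delta(p,p')=(p_1-p_1')(p_2-p_2'),
\]
and the lines of slope $\pm i$ are parallel to the axes. If one of them
contains more than $n/4$ points of $P$, then any point of $P$ off that line
gives more than $n/4$ values of $\Delta$. Otherwise $\Delta\ne0$ on at least
$n^2/2$ ordered pairs. By the Cauchy--Schwarz inequality, it suffices to show
that the equation
\begin{equation}\label{eq:quadruples}
    \Delta(p,p')=\Delta(q,q')\ne0
\end{equation}
has $O(n^3\log n)$ solutions in $P^4$.

\smallskip
\noindent\emph{The lines.}
Consider the $n^2$ distinct lines
\[
    \ell_{pq}:=\{(\lambda,\ q_1-\lambda p_1,\ \lambda q_2-p_2):
    \lambda\in\CC\},\qquad p,q\in P.
\]
Call the pair $(\ell_{pq},\ell_{p'q'})$ {\it good} if \eqref{eq:quadruples}
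holds. The lines of a good pair meet at
$\lambda=(q_1-q_1')/(p_1-p_1')\ne0$. A point with $\lambda\ne0$ lies on at most
$n$ lines, because at such a point $p$ determines $q$.

The line $\ell_{pq}$ lies in the plane $a_1z_1+a_2z_2+a_3z_3=a_0$ exactly when
\[
    a_1-a_2p_1+a_3q_2=0,\qquad a_2q_1-a_3p_2=a_0.
\]
If $a_2a_3\ne0$, then $p$ determines $q$, and the plane contains at most $n$
lines. Call the other planes {\it special}. Every line lies in exactly two
special planes. Two lines in a special plane have $p_1=p_1'$ or $p_2=p_2'$, so
they do not form a good pair.

The lines on an irreducible quadric form at most two conics in Pl\"ucker space,
and $p_1,p_2,q_1,q_2$ are, up to sign, ratios of Pl\"ucker coordinates. If such
a conic contains two of our lines, then one of these four functions is
nonconstant on it, and so takes each value at most twice. Since each function
takes at most $n$ values on our lines, the quadric contains at most $4n$ of
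them.

\smallskip
\noindent\emph{Counting good pairs.}
Fix a power of two $k$ with $2\le k\le n$. Let $X_k$ be the set of points with
$\lambda\ne0$ that lie on at least $k$ and fewer than $2k$ lines. It is enough
to show that $O(n^3)$ good pairs meet in $X_k$.

Call a plane {\it heavy} if it contains more than $kn$ lines. Heavy planes are
special, so there are at most $2n/k$ of them. A good pair that meets on a heavy
plane $\pi$ includes a line not contained in $\pi$, and that line meets $\pi$
only once. Hence the number of good pairs meeting at points of $X_k$ on heavy
planes is at most
\[
    2\cdot\frac{2n}k\cdot n^2\cdot2k=8n^3.
\]

Let $N$ be the number of the other points of $X_k$. The lines through these
points lie in no heavy plane, so at most $kn$ of them lie in any one plane.
Corollary~\ref{cor:lines} gives
\[
    kN\lesssim N^{1/2}n^{3/2}+N^{2/3}nk^{1/3}+N+n^2.
\]
If $k$ exceeds a suitable absolute constant, this implies
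$N\lesssim n^3/k^2+n^2/k\lesssim n^3/k^2$. For the remaining values of $k$, the
same bound follows from Theorem~\ref{thm:two-rich}. These $N$ points carry at
most $4k^2N\lesssim n^3$ good pairs. Summing over the $O(\log n)$ values of $k$
completes the proof.
\end{proof}

\end{document}
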